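\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathcal E}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{A finite honeycomb theorem with sharp boundary term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a honeycomb inequality with optimal boundary term for partitions of convex planar domains. We also determine the unique least-perimeter partition of an equilateral triangle into any triangular number of equal areas, and of a regular hexagon into any centered hexagonal number of equal areas. The proofs combine a hexagonal isoperimetric inequality for cells touching the boundary with an exact identity for the pressures of a planar foam.
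\end{abstract}

\maketitle

\section{Introduction}
Hales' theorem \cite{hales} says that regular hexagons divide the plane into unit areas with the least length per cell. It identifies an exact minimizer on those flat tori which are tiled by regular hexagons, and in that setting Caroccia and Maggi \cite{CM} proved a sharp stability estimate. In the presence of a boundary, the known bounds leave an error of order $\sqrt N$ for $N$ unit cells. For free clusters with simply connected chambers this is enough to show that most cells are almost hexagonal \cite{CDM}, but it does not identify any minimizer. In this paper we find the optimal boundary term for convex containers, and solve the partition problem exactly for infinitely many $N$ in some of them.

Let $\Om\subset\R^2$ be open, bounded and convex. An {\it $N$-partition} of $\Om$ is a family $\E=\{\E(h)\}_{h=1}^N$ of subsets of $\Om$ of finite perimeter, called {\it chambers}, which are disjoint and cover $\Om$ up to null sets. Chambers need not be connected. The {\it length} of $\E$ is
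\[
L(\E)=\frac12\sum_{h=1}^NP(\E(h);\Om)\,,
\]
so that $\pa\Om$ is not counted; see \cite[Part IV]{maggi}. We write $L_N(\Om)$ for the least length of an $N$-partition into equal areas. Throughout the paper,
\[
\la=12^{1/4}=1.86120\ldots\,,\qquad w=\frac{\sqrt3}2\,.
\]
If all chambers have area at most one, \cite[Theorem 1-B]{hales} gives $L(\E)>\la|\Om|-P(\Om)$; a variant with $P(\Om)/2$ is used in \cite{BH}. Our first result gives the best coefficient.

\begin{theorem}\label{thm inequality}
If $\Om$ is a bounded convex open set and $\E$ is a partition of $\Om$ into chambers of area at most one, then
\begin{equation}\label{main}
L(\E)\ge12^{1/4}\,|\Om|-\frac{\sqrt3}4\,P(\Om)-0.36\,.
\end{equation}
\end{theorem}

\begin{remark}
{\rm By Theorem \ref{thm exact} below, the two sides of \eqref{main} differ by less than $1/2$ for arbitrarily large equilateral triangles and regular hexagons. Hence neither coefficient can be improved. The undivided disk of unit area shows that $0.36$ cannot be replaced by $0.32$.}
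\end{remark}

Let $\LL$ be the triangular lattice with minimal distance one. By a {\it lattice polygon} we mean a non-degenerate closed convex polygon $Z$ with vertices in $\LL$ and sides parallel to unit vectors of $\LL$. Let $\Om_Z$ be the open polygon obtained by moving the line of each side of $Z$ outward by $\sqrt3/4$. Given a finite set $B\subset\R^2$, a {\it power diagram of $\Om$ with sites $B$} is the partition of $\Om$ into the regions where a function $\max_{\xi\in B}(\xi\cdot x-t_\xi)$, $t_\xi\in\R$, is affine. Exactly one such diagram gives the same area to every site \cite{AHA}. Our main result is the following.

\begin{theorem}\label{thm exact}
If $Z$ is a lattice polygon and $N=\#(Z\cap\LL)$, then
\[
L_N(\Om_Z)=2\,|\Om_Z|-\frac{\sqrt3}4\,P(\Om_Z)\,.
\]
Up to relabeling and null sets, the only minimizer is the equal-area power diagram with sites $Z\cap\LL$. Its chambers are convex polygons, and its interfaces are segments which meet in threes at $120$ degrees and meet $\pa\Om_Z$ orthogonally.
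\end{theorem}

If $Z$ is an equilateral triangle or a regular hexagon, then so is $\Om_Z$. By scaling we obtain:

\begin{corollary}
If $\Om$ is an equilateral triangle with inradius $r$ and $N=k(k+1)/2$, then $L_N(\Om)=3(k-1)\,r$. If $\Om$ is a regular hexagon with inradius $r$ and $N=3k^2+3k+1$, then $L_N(\Om)=6k\,r$. In both cases, for every $k\ge1$, the minimizer is unique.
\end{corollary}

Shortest divisions of a planar domain were studied by Bleicher \cite{bleicher}. Cox and Flikkema \cite{CF} computed candidate minimizers for $N\le42$ in the triangle, the hexagon and other polygons. As far as we know, there was no fixed planar domain in which minimizers had been identified for infinitely many $N$. For the remaining values of $N$ we obtain the first two terms of the minimal length.

\begin{theorem}\label{thm asymptotic}
If $\Om$ is a convex polygon all of whose angles are $60$ or $120$ degrees, then
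\[
L_N(\Om)=12^{1/4}\sqrt{N\,|\Om|}-\frac{\sqrt3}4\,P(\Om)+o(1)\qquad\mbox{as $N\to\infty$}\,.
\]
\end{theorem}

We do not determine the second term for other domains, such as the square or the disk.

The proof of Theorem \ref{thm inequality} does not use Hales' theorem, but it follows his strategy, which extends that of Fejes T\'oth \cite{FT}: one proves an inequality for a single cell, with correction terms that cancel between neighbors. The truncation of the areas between edges and chords, the reflection of concave edges, and the deletion of edges all come from \cite{hales}. Here the part of $\pa\Om$ bounding a cell is given the weight $w$, and a new correction accounts for the tilt of the edges reaching $\pa\Om$. The chordal isoperimetric inequality of \cite{hales,CM} is replaced by a stretching argument which needs no bound on the lengths of the edges.

The cell inequality loses a small constant at each corner, so it does not yield Theorem \ref{thm exact} by itself. The second ingredient is an identity, Lemma \ref{lemma identity}, which expresses the length of a stationary partition through its number of cells and its pressures. It comes from computing areas in Maxwell's reciprocal figure; for reciprocal figures of foams and tissues see \cite{moukarzel,CBS}. Together, the two ingredients show that the pressures of a minimizer are almost constant in $\ell^2$, with a bound independent of $N$. Since the total curvature of each cell is a multiple of $\pi/3$, they must then be constant.

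Section \ref{section polygons} contains an isoperimetric inequality for polygons having some sides on $\pa\Om$. In section \ref{section cells} we prove the cell inequality and the pressure identity. The three theorems are proved in section \ref{section proofs}. All numerical estimates reduce to the evaluations of elementary functions indicated in the text.

\section{An isoperimetric inequality for polygons with walls}\label{section polygons}
In this section and the next, $\Om$ is a convex polygon, whose vertices we call {\it corners}. We use Wulff's inequality in the following form. If $K$ is a convex body containing the origin, $h_K$ is its support function, and $\Gamma$ is a closed Lipschitz curve with right-hand unit normal $\nu$ and signed area $V\ge0$, then
\begin{equation}\label{wulff}
\int_\Gamma h_K(\nu)\,ds\ge2\sqrt{|K|\,V}\,.
\end{equation}
This follows by applying the usual inequality \cite[Chapter 20]{maggi} to the superlevel sets of the winding number of $\Gamma$.

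Take two lines whose normals form an angle $\theta<\pi$. Together with the perpendiculars from the origin they bound a quadrilateral. If their distances from the origin are $(1,1)$, $(1,w)$ or $(w,w)$, its area is, respectively,
\[
k_0(\theta)=\tan\frac\theta2\,,\qquad k_1(\theta)=\frac{4\sqrt3-7\cos\theta}{8\sin\theta}\quad\Big(\theta\ge\frac\pi6\Big)\,,\qquad k_2(\theta)=\frac34\tan\frac\theta2\,.
\]
We set
\[
\Psi_i(\theta)=\frac{\la\,\theta}{2\pi}\,\log\frac{2\pi\,k_i(\theta)}{\la^2\,\theta}\,,\qquad c(\theta)=\max\{0,-\Psi_2(\theta)\}\,.
\]
The ratio $c(\theta)/\theta$ is non-increasing, and
\begin{equation}\label{c values}
c(\theta)\le0.1142\,\theta\,,\quad c\Big(\frac\pi3\Big)=0.08923\ldots\,,\quad c\Big(\frac43\Big)\ge0.065\cdot\frac43\,,\quad c\Big(\frac{2\pi}3\Big)=0\,.
\end{equation}
Finally, let
\[
b=\frac\la{3\sqrt3}-\frac\la{2\pi}=0.061969\ldots\,,\qquad b'=\frac{5\la}{48\sqrt3}=0.111934\ldots\,,
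\]
and let $\chi(t)$ be the truncation of $b't$ to $[-0.02,0.02]$. Note that $b\pi/3=0.06489\ldots$

\begin{lemma}\label{lemma sectors}
One has
\begin{align}
\Psi_0(\theta)&\ge b\,(\theta-\pi/3)&&\mbox{for $0<\theta<\pi$}\,,\label{psi0}\\
\Psi_1(\pi/2+t)&\ge b\,t+\chi(t)&&\mbox{for $-\pi/3\le t<\pi/2$}\,.\label{psi1}
\end{align}
At $t=-\pi/3$ the two sides of \eqref{psi1} differ by at least $0.04$.
\end{lemma}

\begin{proof}
Since $\log(\tan x/x)$ has non-negative Taylor coefficients, $\Psi_0$ is convex, and the right-hand side of \eqref{psi0} is its tangent at $\pi/3$.

Let $u=\log k_1$ and $\gamma=4\sqrt3/7$. Then
\[
u'=\frac{1-\gamma\cos\theta}{(\gamma-\cos\theta)\sin\theta}\ge\frac1{\sin\theta}\,,\qquad
u''=\frac1{\sin^2\theta}-\frac{1-\gamma\cos\theta}{(\gamma-\cos\theta)^2}\,.
\]
The product of the last fraction with $1-\cos\theta$ is decreasing, and is less than $1.11$ at $\pi/4$. Hence, on $[\pi/4,\pi)$,
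\[
\frac{2\pi}\la\,\Psi_1''\ge\frac{1-\theta\cot\theta}{\sin\theta}+\frac1{\sin\theta}-\frac1\theta-\frac{0.11\,\theta}{1-\cos\theta}\ge\frac\theta3+\frac\theta6-0.38\,\theta>0\,.
\]
As $\Psi_1(\pi/2)=0$ and $\Psi_1'(\pi/2)=b+b'$, this proves \eqref{psi1} when $b't\ge-0.02$.

It remains to check that $\Psi_1(\theta)-b(\theta-\pi/2)\ge-0.02$ on $[\pi/6,\pi/2]$. At $\theta=1.2$ this function has value $-0.0183\ldots$ and slope $-0.0027\ldots$, which suffices on $[\pi/4,\pi/2]$ by convexity. On $[\pi/6,\pi/4]$ the ratio $k_1(\theta)/\theta$ increases, so $\Psi_1(\theta)\ge-(\la\theta/2\pi)\log(4/3)$, and the function is at least $-0.0183$. The last assertion follows from $\Psi_1(\pi/6)=-0.0446\ldots$
\end{proof}

A {\it wall} is a non-degenerate closed arc of $\pa\Om$, oriented counterclockwise, whose end-points are not corners. These end-points are its {\it contact points}. A {\it polygon with walls} is a closed oriented curve $\Pi$ which runs alternately along $m\ge1$ disjoint walls and along $m$ polygonal {\it chains}, contained in $\Om$ except for their end-points. We also allow $m=0$, in which case $\Pi$ is a closed polygonal line in $\Om$. Self-intersections are permitted. The vertices of $\Pi$ lying in $\Om$ are its {\it junctions}, and $n$ is their number. The {\it tilt} at a contact point is the exterior angle of $\Pi$ there, minus $\pi/2$.

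Let $S(\Pi)$ be the length of $\Pi$, with the walls counted with weight $w$, and let $V(\Pi)$ be its signed area. Define
\begin{equation}\label{Y}
Y(\Pi)=b\,\Big(2\pi-\frac\pi3\,n-\pi\,m\Big)+\sum\chi(t)-\sum\big(b\,\theta+c(\theta)\big)\,,
\end{equation}
where $t$ runs over the $2m$ tilts, and $\theta$ over the exterior angles of the corners lying on the walls of $\Pi$.

We call a chain {\it exceptional} if it has exactly one junction, does not turn strictly to the left there, and has two non-negative tilts. Let $j(\Pi)$ be the number of exceptional chains. It is only needed for an induction, and will vanish in our application.

\begin{proposition}\label{prop polygon}
Every polygon with walls satisfies
\begin{equation}\label{polygon}
S(\Pi)^2\ge4\la^2\,\exp\Big(\frac{Y(\Pi)-0.02\,j(\Pi)}\la\Big)\,V(\Pi)\,.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $V(\Pi)>0$.

\medskip

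\noindent{\it Step one}: We prove \eqref{polygon}, without the term $j$, when $\Pi$ bounds a convex set. In this step a chain may also be a segment of $\pa\Om$. The outer normals of a chain lie in an arc of the unit circle between two normals of walls. Let $G\ge0$ be the length of this arc. If $G\le\pi/3$, we discard the normals of the chain. If $G>\pi/3$, we move those which are closer than $\pi/6$ to an end of the arc to distance exactly $\pi/6$ from that end.

Let $K$ be the intersection of the half-planes $\{x\cdot\nu\le w\}$, for $\nu$ a normal of a wall, and $\{x\cdot\nu\le1\}$, for $\nu$ any other resulting normal. Each normal that was discarded or moved belongs to the normal cone of $K$ at a point of the closed unit disk. Hence $S(\Pi)\ge\int_\Pi h_K(\nu)$, and by \eqref{wulff} it suffices to show $\la\log(|K|/\la^2)\ge Y(\Pi)$.

The feet of the perpendiculars from the origin to the defining lines all belong to $K$. So $K$ splits into quadrilaterals of the three types above, whose angles $\theta$ add up to $2\pi$. By Jensen's inequality,
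\[
\la\log\frac{|K|}{\la^2}\ge\sum\Psi_i(\theta)\,.
\]
If $m=0$ we conclude by \eqref{psi0}. Otherwise each corner contributes at least $-c(\theta)$. It is then enough to show that a chain with $n'$ junctions and tilts $t_1,t_2$ contributes at least
\begin{equation}\label{chain}
b\,\Big(G-\pi-\frac\pi3\,n'\Big)+\chi(t_1)+\chi(t_2)\,.
\end{equation}
If $G\le\pi/3$, then $t_1,t_2\le-\pi/6$, and \eqref{chain} is at most $b(G-\pi)-0.04\le-0.1142\,G$; we conclude by \eqref{c values}. If $G>\pi/3$, we add \eqref{psi0} and \eqref{psi1}. Moving normals at the first end of the arc does not increase $n'$ and does not change $\chi(t_1)$. It may change $\chi(t_2)$, by at most $0.04$, and this is covered by the last assertion of Lemma \ref{lemma sectors}. The same applies at the other end.

\medskip

\noindent{\it Step two}: Let $\Pi$ be simple, and let $\Pi'$ be the boundary of its convex hull, with the same walls. Then $\Pi'$ is obtained by dropping some junctions, $S(\Pi')\le S(\Pi)$ and $V(\Pi')\ge V(\Pi)$. Each dropped junction raises the first term in \eqref{Y} by $b\pi/3>0.06$. A tilt can only change if the adjacent junction is dropped. The resulting loss in $\sum\chi(t)$ is at most $0.04$ for a junction adjacent to one contact point. For a junction adjacent to two, it is at most $0.06$ if one of the tilts is negative. Otherwise the chain is exceptional, and the loss is at most $0.08$. Thus $Y(\Pi')\ge Y(\Pi)-0.02\,j(\Pi)$, and step one gives \eqref{polygon}.

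\medskip

\noindent{\it Step three}: Under small displacements of junctions and contact points, $S$, $V$ and $Y$ are continuous and $j$ does not increase. We may therefore assume that all self-intersections are transversal double points interior to sides, and argue by induction on their number. At such a point $\Pi$ splits into two polygons with walls $\Pi_1$ and $\Pi_2$, each with one new junction. The quantities $S$, $V$ and $m$ are additive, and $n_1+n_2=n+2$. Either $m_2=0$ and $n_2\ge3$, or $m_2,n_2\ge1$. In both cases
\[
Y(\Pi_1)-Y(\Pi)\ge\frac{b\pi}3\,(n_2-2+3m_2)-0.04\,m_2>0.02\,,
\]
while $j(\Pi_1)\le j(\Pi)+1$. The same holds for $\Pi_2$. So both pieces satisfy \eqref{polygon} with the exponential factor of $\Pi$, and we conclude by the subadditivity of the square root.
\end{proof}

\section{Minimal partitions of a convex polygon}\label{section cells}
Fix $v_1,\dots,v_N\in(0,1]$ with sum $|\Om|$. We replace the area constraints by a penalty: in this section $\E$ is a minimizer, among all $N$-partitions of $\Om$, of
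\begin{equation}\label{penalized}
L(\E)+\frac52\,U(\E)\,,\qquad U(\E)=\sum_{h=1}^N\big(v_h-|\E(h)|\big)_+\,.
\end{equation}
Minimizers exist by compactness, empty chambers being allowed. We assume $L(\E)>0$. The connected components of the chambers are called {\it cells}. We first collect some standard facts.

\begin{lemma}\label{lemma structure}
{\rm(i)} The interface of $\E$ consists of finitely many circular arcs or segments, called edges. They meet in threes at $120$ degrees in $\Om$, and meet $\pa\Om$ one at a time, orthogonally and away from the corners.

{\rm(ii)} Each cell is bounded by a simple closed curve, and no edge has both ends on the same side of $\Om$.

{\rm(iii)} There are pressures $p_h$, defined up to a common constant, such that an edge between $\E(h)$ and $\E(k)$ has curvature $p_h-p_k$, counted as positive if it bulges out of $\E(h)$. Moreover $|p_h-p_k|\le5/2$, with equality if $0<|\E(h)|<v_h$ and $|\E(k)|>v_k$.

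{\rm(iv)} Each edge of a cell $F$ has length at most $\frac52|F|$.
\end{lemma}

\begin{proof}
We have $L(\E)\le L(\E')+\frac52\sum_h|\E(h)\Delta\E'(h)|$ for every $\E'$. In an open set where such an inequality holds, the interface is a locally finite union of $C^{1,1}$ curves meeting in threes at $120$ degrees \cite[Theorem 5.2]{CLM}. The inequality is preserved by even reflection across a side of $\Om$. The reflected interface contains no curve along that side, so by symmetry it has no triple point on the side and crosses it orthogonally.

At a corner, comparison with cones gives the usual monotonicity formula, and blow-ups are minimizing unions of rays in an angle smaller than $\pi$. If there were any rays, an outermost one would make an acute angle with the nearby side, and dropping a perpendicular would shorten it. So the interface has length $o(r)$ within distance $r$ of the corner, and it misses arbitrarily small circles centered there. Filling the inside of such a circle with the surrounding chamber saves the enclosed length $\ell$ and changes the areas by $O(\ell^2)$. Hence $\ell=0$.

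The first variation formula gives constant curvatures and pressures. Transferring an area $\varepsilon$ from $\E(k)$ to $\E(h)$ changes $L$ by $(p_h-p_k)\varepsilon+o(\varepsilon)$. It changes $U$ by at most $|\varepsilon|$, and by exactly $-\varepsilon$ in the last case of (iii). This proves (i) and (iii).

A component of the interface meeting at most one side of $\Om$ could be translated (along that side, if any), with all that it encloses, until it first touches the remaining interface or another side. The result would be a minimizer violating (i). Thus the interface and $\pa\Om$ form a connected trivalent plane graph. It has no bridges, because each edge separates different chambers, and (ii) follows. For (iv), give $F$ to the chamber on the other side of the edge.
\end{proof}

Let $F$ be a cell, with $n$ junctions and $m$ walls, and thus with $n+m$ edges. Note that $n\ge2$ if $m=0$. Let $S(F)$ be its perimeter, with walls weighted by $w$. For an edge $e$ of $F$, let $\ell_e$ and $\ka_e$ be its length and curvature, let $\de_e=\ka_e\ell_e/2\in(-\pi,\pi)$, and let
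\begin{equation}\label{segment}
a_e=\frac{\de_e-\sin\de_e\cos\de_e}{8\,\de_e^3}\;\ka_e\,\ell_e^3
\end{equation}
be the signed area between $e$ and its chord. Let $\bar a_e$ be the truncation of $a_e$ to $[-0.27,0.27]$. Dido's inequality $\ell_e^2\ge2\pi|a_e|$ gives
\begin{equation}\label{dido}
\ell_e\ge4.82\,|\bar a_e|\,.
\end{equation}
If $\theta$ runs over the exterior angles of the corners of $F$, the Gauss--Bonnet theorem reads
\begin{equation}\label{GB}
2\sum_e\de_e=2\pi-\frac\pi3\,n-\pi\,m-\sum\theta\,.
\end{equation}

Replacing the edges of $F$ by their chords we get a polygon with walls $\Pi_F$, whose tilt at a contact point of $e$ is $\de_e$. It has no exceptional chain. Indeed, let two edges $e,e'$ form a chain. Gauss--Bonnet for the part of $\Om$ to the left of $e\cup e'$ gives $\de_e+\de_{e'}\le\pi/3$. So if both tilts are non-negative, the chords turn by $\pi/3+\de_e+\de_{e'}\in(0,\pi)$.

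We write $Y(F)=Y(\Pi_F)$. By \eqref{Y}, $Y(F)\le0.26$. By \eqref{GB},
\begin{equation}\label{Y edges}
Y(F)=\sum_ey_e-c(F)\,,\qquad y_e=2b\,\de_e+i_e\,\chi(\de_e)\,,\qquad c(F)=\sum c(\theta)\,,
\end{equation}
where $i_e\in\{0,1,2\}$ is the number of ends of $e$ on $\pa\Om$. The {\it deficit} of $F$ is
\[
d(F)=S(F)+\la\sum_e\bar a_e-Y(F)-2\la\min\{1,|F|\}\,.
\]
Both $\bar a_e$ and $y_e$ change sign when $e$ is seen from the other side. Therefore, setting $\hat L=L(\E)+\frac{\sqrt3}4P(\Om)$, we have
\begin{equation}\label{sum}
\sum_Fd(F)=2\hat L+c(\Om)-2\la\sum_F\min\{1,|F|\}\le2\hat L+c(\Om)-2\la\big(|\Om|-U(\E)\big)\,,
\end{equation}
where $c(\Om)$ is the sum of $c(\theta)$ over all corners.

\begin{lemma}\label{lemma cell}
Every cell satisfies $d(F)\ge0$. Moreover, with $\rho=\min\{1,|F|^{1/2}\}$,
\begin{align}
d(F)&\ge0.613\,S(F)-Y(F)-2\la\rho^2\,,\label{d perimeter}\\
d(F)&\ge(1-\rho)(3.21\,\rho-0.26)\,.\label{d area}
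\end{align}
If $\rho\ge0.9$ and $F$ has $r$ corners of exterior angle $\pi/3$, then
\begin{equation}\label{d count}
d(F)\ge0.0648\,n+0.0998\,m+0.099\,r-0.567\,,
\end{equation}
and $0.3$ can be added to the right-hand side if $\sum_e(\bar a_e)_-\ge1/2$.
\end{lemma}

\begin{proof}
We omit the argument $F$. Inequality \eqref{d perimeter} follows from \eqref{dido}.

\medskip

\noindent{\it Step one}: We start with a rough isoperimetric bound. Let $K_0$ be the intersection of the unit disk with the half-planes $\{x\cdot\nu\le w\}$, where $\nu$ runs over the normals of the walls of $F$. Set
\[
\s=2\sqrt{|K_0|}\,,\qquad D=2\sqrt\pi-\s\,,\qquad\Delta=2\la+Y-\s\,.
\]
Since $|K_0|\ge3\pi/4$, we have $0\le D\le0.475$ and $D\le0.6048\,(\pi-|K_0|)$. Each wall removes from the disk a cap of area $\pi/6-\sqrt3/4$. Each corner removes, in addition, at most one such cap and at most $\theta/8$. Thus
\[
D\le0.0548\,m+\sum\min\{0.0756\,\theta,0.0548\}\,.
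\]
By \eqref{c values}, distinguishing $\theta\le4/3$ and $\theta\ge4/3$, each term of this sum is at most $\frac23(b\theta+c(\theta))$. Then \eqref{Y} gives $Y+\frac32D\le0.317$, and
\begin{equation}\label{Delta}
\Delta\le\frac{1-D}2\,,\qquad\Delta\le0.567-0.0648\,n-0.0998\,m-0.099\,r\,.
\end{equation}
Let $A_\pm=\sum_e(a_e)_\pm$. Reflecting the concave edges across their chords and applying \eqref{wulff} with $K_0$, we get
\begin{equation}\label{reflect}
S\ge\s\sqrt{|F|+2A_-}\,.
\end{equation}
The function $g(x)=\s(\sqrt{1+2x}-1)-\la x$ is concave in $x$ and affine in $D$. Evaluating it at the end-points of the intervals involved gives
\begin{equation}\label{g}
g\ge0\ \mbox{ on }[0,1.4]\,,\qquad g\ge0.3\ \mbox{ on }[0.5,1.4]\,,\qquad g\ge\frac{1-D}2\ \mbox{ on }[0.6,1.4]\,.
\end{equation}

Let $\rho\ge0.9$ and $x=\rho^{-1}\sum_e(\bar a_e)_-$. By \eqref{reflect} and \eqref{dido},
\[
S+\la\sum_e\bar a_e\ge\rho\,\max\{\s+g(x),2.95\,x\}\ge\rho\,(\s+\tau)\,,
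\]
where $\tau=0$ in general and $\tau=0.3$ if $x\ge1/2$. Since $\rho(\s+\tau)-2\la\rho^2$ decreases for $\rho\ge0.9$, we find $d\ge\tau-\Delta$. This proves \eqref{d count} and its improvement.

\medskip

\noindent{\it Step two}: Assume $|F|\ge1$, and let $t=\min\{A_+,0.27\}$ and $x=\min\{A_-,S/4.82\}$. We claim that
\begin{equation}\label{d0}
d_0:=S+\la\,(t-x)-2\la-Y\ge0\,.
\end{equation}
If $x\ge1.4$, then $d_0\ge2.95\,x-2\la-0.26>0$. Otherwise we use $d_0\ge g(x)+\la t-\Delta$, which follows from \eqref{reflect}. By \eqref{Delta} and \eqref{g}, this proves the claim if $x\ge0.6$ or $t=0.27$. Since $S\ge\s>3$, in the remaining case $x=A_-$, $t=A_+$, and
\[
A:=\sum_ea_e=t-x\in(-0.6,0.27)\,.
\]
Let $X=S-S(\Pi_F)\ge0$. As $V(\Pi_F)\ge1-A$, Proposition \ref{prop polygon} and $e^u\ge1+u$ give $S-X\ge2\la+Y+\la\log(1-A)$. That is,
\begin{equation}\label{first}
d_0-X\ge-\la\,\varphi(A)\,,\qquad\varphi(A)=-A-\log(1-A)\,.
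\end{equation}
This settles the case $A=0$.

If $A\ne0$, let $\mu=0.6/A$, so that $|\mu|>1$. Stretch each edge by the factor $\mu$ in the direction orthogonal to its chord. Parametrize the edge by arclength as $(x_1,x_2)$, with the $x_1$-axis along the chord. The speed of the stretched curve is
\[
\sqrt{1+(\mu^2-1)(x_2')^2}\le1+(\mu^2-1)(1-x_1')\,.
\]
So the total length grows by at most $(\mu^2-1)X$, while the signed area becomes $|F|-A+\mu A$. By \eqref{wulff},
\begin{equation}\label{second}
d_0+(\mu^2-1)\,X\ge\s\big(\sqrt{1.6-A}-1\big)+\la A-\Delta\,.
\end{equation}
Eliminating $X$ between \eqref{first} and \eqref{second}, we obtain
\[
\mu^2d_0\ge R:=\s\big(\sqrt{1.6-A}-1\big)+\la A-\frac{1-D}2-\la\,(0.36-A^2)\,\frac{\varphi(A)}{A^2}\,.
\]
Since $R$ is affine in $D$, it suffices to consider $D=0$ and $D=0.475$. If $A<0$, then $\varphi(A)\le A^2/2$ and $\sqrt{1.6-A}\ge1.2649+0.3638\,|A|$. In the two cases $R$ is thus at least
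\[
0.104-0.572\,|A|+0.93\,A^2\qquad\mbox{and}\qquad0.215-0.745\,|A|+0.93\,A^2\,,
\]
and both quadratics have negative discriminant. If $0<A<0.27$, then $\varphi(A)/A^2\le0.5+0.42\,A$ and $\sqrt{1.6-A}\ge1.2649-0.414\,A$, whence $R\ge0.104+0.11\,A$. This proves \eqref{d0}.

\medskip

\noindent{\it Step three}: Step two used only Proposition \ref{prop polygon} and \eqref{wulff}, and $Y$ is scale invariant. So \eqref{d0} applies to $F/\rho$. If $t$ and $x$ refer to $F/\rho$, then $\sum_e\bar a_e\ge\rho^2t-\rho x$ by \eqref{dido}. Hence
\[
d\ge(1-\rho)\big((2-t)\la\rho-Y\big)\,,
\]
which implies \eqref{d area}, and $d\ge0$ when $\rho\ge0.1$. Finally, $|\ka_e|\le5/2$ and \eqref{Y edges} give $Y\le\frac52(b+b')S\le0.435\,S$. Since $S\ge3\rho$, \eqref{d perimeter} yields $d\ge0.53\,\rho-2\la\rho^2\ge0$ when $\rho\le0.1$.
\end{proof}

We now turn to the pressures. Let $\nu_1,\nu_2,\dots$ be the outer normals to the sides of $\Om$, and let $H=(H_k)$ be its support numbers. For $u=(u_k)$, let $Q(u)$ be the signed area of the closed polygon formed by the consecutive lines $\{x\cdot\nu_k=u_k\}$. This is a quadratic form, and $2Q(u,u')=\sum_ku_k'\,l_k(u)$, where $l_k(u)$ are the signed side lengths. Minkowski's inequality, with its equality case \cite[Section 7.2]{schneider}, applied to $H$ and $H+\varepsilon u$, gives
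\begin{equation}\label{minkowski}
Q(u,H)=0\quad\Rightarrow\quad Q(u)\le0\,,
\end{equation}
with equality only if $u_k=\xi\cdot\nu_k$ for some $\xi\in\R^2$ and all $k$. We set
\[
\varepsilon_\Om=\frac{\sqrt3}8\,Q(\mathbf 1)-1\,,\qquad\mbox{where}\quad Q(\mathbf 1)=\sum_{\rm corners}\tan\frac\theta2\,.
\]

Let $p_F$ be the pressure of the chamber containing $F$. We fix the free constant by requiring that
\begin{equation}\label{normalization}
q_F=p_F-\frac{\hat L}{2|\Om|}\qquad\mbox{satisfies}\qquad\sum_Fq_F\,|F|=0\,.
\end{equation}
There are affine maps $z_F(x)=p_Fx-\xi_F$ such that
\begin{equation}\label{jump}
z_F-z_{F'}=\nu\qquad\mbox{on each edge between $F$ and $F'$}\,,
\end{equation}
where $\nu$ is the unit normal pointing into $F'$. Indeed, $(p_F-p_{F'})x-\nu$ is constant along the edge, these constants add up to zero around each junction, and $\Om$ is simply connected. Let $z=z_F$ on $F$. Since edges meet $\pa\Om$ orthogonally, $z\cdot\nu_k$ is constant on the $k$-th side. We denote its value by $u_k+\sqrt3/4$.

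\begin{lemma}\label{lemma identity}
If $\E$ has $M$ cells, then $Q(u,H)=0$ and
\begin{equation}\label{identity}
\frac{\hat L^2}{4|\Om|}=\frac{\sqrt3}2\,(M+\varepsilon_\Om)-Q(u)+\sum_F\Big(q_F^2\,|F|-\frac12\,q_F\,S(F)\Big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The divergence theorem gives $2\sum_Fp_F|F|=\hat L+2Q(u,H)$. By \eqref{normalization}, $Q(u,H)=0$.

Next, $2p_F^2|F|=\oint_{\pa F}z_F\times dz_F$, and we add these equations. By \eqref{jump}, an edge with $F$ on its left and $F'$ on its right contributes the integral of
\[
(z_F-z_{F'})\times d(z_F+z_{F'})-d(z_F\times z_{F'})=(p_F+p_{F'})\,ds-d(z_F\times z_{F'})\,.
\]
At a junction, the three values of $z$ form a positively oriented equilateral triangle of unit side. So the three end-point terms add up to $-\sqrt3/2$.

At a contact point, the end-point term is the integral of $z\times dz$ along the jump of $z$. Together with the walls, these terms give twice the area enclosed by the curve that $z$ describes along $\pa\Om$, namely $2Q(u+\frac{\sqrt3}4\mathbf 1)$. The total signed length of that curve is $\int_{\pa\Om}p-n_C$, where $n_C$ is the number of contact points. Hence
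\[
Q\Big(u+\frac{\sqrt3}4\mathbf 1\Big)=Q(u)+\frac{\sqrt3}4\Big(\int_{\pa\Om}p-n_C\Big)-\frac3{16}\,Q(\mathbf 1)\,.
\]
By Euler's formula there are $2M-2$ junctions and contact points in all. Therefore
\[
\sum_Fp_F^2\,|F|=\frac12\sum_Fp_F\,S(F)-\frac{\sqrt3}2\,(M+\varepsilon_\Om)+Q(u)\,.
\]
Now \eqref{identity} follows from \eqref{normalization} and $\sum_FS(F)=2\hat L$.
\end{proof}

\section{Proof of Theorem \ref{thm inequality}, Theorem \ref{thm exact} and Theorem \ref{thm asymptotic}}\label{section proofs}

\begin{proof}[Proof of Theorem \ref{thm inequality}]
By restricting the partition to inscribed polygons, we may assume that $\Om$ is a polygon. Call the given partition $\E_0$, let $v_h$ be the areas of its non-null chambers, and let $\E$ minimize \eqref{penalized}. By \eqref{c values}, $c(\Om)\le0.72$. If $L(\E)>0$, then \eqref{sum} and Lemma \ref{lemma cell} give
\[
L(\E)+\frac{\sqrt3}4P(\Om)\ge\la\,\big(|\Om|-U(\E)\big)-0.36\,.
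\]
If $L(\E)=0$, then $|\Om|-U(\E)\le\min\{1,|\Om|\}$, and the same bound follows from the isoperimetric inequality. We conclude because $L(\E_0)\ge L(\E)+\frac52U(\E)$ and $\la<5/2$.
\end{proof}

The upper bounds in the other two theorems come from one observation. Let $\mathcal P$ be a power diagram of $\Om$ with sites in $\LL$, and let $\xi(x)$ be the site of the chamber containing $x$. Across each interface, $\xi$ jumps by at least one in the normal direction. The divergence theorem then gives
\begin{equation}\label{upper}
L(\mathcal P)\le\int_{\pa\Om}\xi\cdot\nu_\Om\,.
\end{equation}
We also note that, by Pick's formula $|Z|=\frac{\sqrt3}4(2\,\#(Z\cap\LL)-P(Z)-2)$,
\begin{equation}\label{pick}
|\Om_Z|=|Z|+\frac{\sqrt3}4P(Z)+\frac3{16}Q(\mathbf 1)=\frac{\sqrt3}2\,\big(\#(Z\cap\LL)+\varepsilon_{\Om_Z}\big)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm exact}]
Let $Z$ have $\alpha\in\{0,1,2,3\}$ acute angles and $6-2\alpha$ obtuse ones. Let $\Om$ be the dilation of $\Om_Z$ with area $N$, so that $\varepsilon_\Om=(\alpha-2)/8$. By \eqref{upper}, the equal-area power diagram of $\Om_Z$ with sites $Z\cap\LL$ has length at most $2|\Om_Z|-\frac{\sqrt3}4P(\Om_Z)$. By \eqref{pick}, after dilation this number becomes
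\[
L_*=\la\sqrt{N(N+\varepsilon_\Om)}-\frac{\sqrt3}4\,P(\Om)\,.
\]
Let $\E$ be any minimizer of \eqref{penalized} with all $v_h=1$, and write $U=U(\E)$. Then
\begin{equation}\label{comparison}
L(\E)+\frac52\,U\le L_*\,.
\end{equation}
We shall prove that $U=0$, that $L(\E)=L_*$, and that $\E$ is the dilated power diagram. This implies the theorem, since every unit-area partition of length at most $L_*$ is then a minimizer of \eqref{penalized}. As $N\ge3$, the isoperimetric inequality gives $L_*<\la N-2<\frac52(N-1)$. So $L(\E)>0$ and section \ref{section cells} applies.

\medskip

\noindent{\it Step one}: We derive the basic inequality \eqref{master} for the pressures. By \eqref{sum} and \eqref{comparison},
\begin{equation}\label{eta}
\sum_Fd(F)+(5-2\la)\,U\le\eta:=\la\,\varepsilon_\Om+c(\Om)\le0.0702+0.0542\,\alpha\le0.233\,.
\end{equation}
Thus $U\le0.183$, and all chambers have area between $0.817$ and $1.183$. By \eqref{d area}, no cell has $\rho\in[0.17,0.91]$. So each cell is either {\it small}, with $|F|<0.029$, or {\it large}, with $|F|>0.828$. A chamber contains at most one large cell.

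Regard $q$ as a vector of $\R^N$, with Euclidean norm $\|q\|$, and define $f\in\R^N$ by
\[
f_h=\sum_{F\subset\E(h)}\Big(d(F)-c(F)-2\la\,(|F|-1)_+\Big)\,.
\]
For each edge let $G_e=\ka_e\,(y_e-\la\bar a_e)$, which does not depend on the side from which $e$ is seen. By \eqref{normalization} and the definition of $d$,
\[
\sum_Fq_FS(F)=\sum_Fq_F\big(S(F)-2\la|F|\big)=q\cdot f+\sum_eG_e\,,
\]
where each edge is counted once. By \eqref{comparison}, the left-hand side of \eqref{identity} is at most $\frac{\sqrt3}2(N+\varepsilon_\Om)$. Hence, by \eqref{minkowski},
\begin{equation}\label{master}
\frac{\sqrt3}2\,(M-N)+\sum_h|\E(h)|\,q_h^2\le\frac12\,\|f\|\,\|q\|+\frac12\sum_eG_e\,.
\end{equation}

\medskip

\noindent{\it Step two}: We estimate $G_e$, choosing the side for which $\ka_e\ge0$. If $i_e=2$, then $\de_e$ is a multiple of $\pi/6$, so that $2\chi(\de_e)\le b'\de_e$. Therefore
\begin{equation}\label{ye}
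y_e\le\beta_e\,\ka_e\ell_e\,,\qquad\beta_e=\begin{cases}0.062&\mbox{if $i_e=0$}\,,\\0.118&\mbox{if $i_e\ge1$}\,.\end{cases}
\end{equation}
Also $y_e\le0.124\,\de_e+0.04<0.27\la$, so $G_e\le0$ if $\bar a_e=0.27$. If $\de_e\ge\pi/3$, then \eqref{segment} and $\ka_e\le5/2$ give $\la a_e\ge0.174\,\de_e\ge y_e$, and again $G_e\le0$. The fraction in \eqref{segment} is decreasing, so in the remaining case $\la\bar a_e\ge0.124\,\ka_e\ell_e^3$. Maximizing $\beta_e\ell-0.124\,\ell^3$ over $\ell\ge0$, we get
\begin{equation}\label{Ge}
G_e\le C_e\,\ka_e^2\,,\qquad C_e=\begin{cases}0.017&\mbox{if $i_e=0$}\,,\\0.045&\mbox{if $i_e\ge1$}\,.\end{cases}
\end{equation}
For a large cell $F$, counting chain by chain and using \eqref{d count} and \eqref{eta}, we have
\[
\sum_{e\subset\pa F}C_e\le0.55\,(0.0648\,n+0.0998\,m)\le0.44\,.
\]
Since $\ka_e^2\le2q_F^2+2q_{F'}^2$, the edges between large cells contribute at most $0.44\,\|q\|^2$ to $\frac12\sum G_e$.

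The edges of a small cell have $\ell_e\le0.0725$ and $|\de_e|\le0.091$, by Lemma \ref{lemma structure}. By \eqref{GB} there are at most seven of them. By \eqref{ye}, they contribute at most $0.19$ in total to $\frac12\sum G_e$.

\medskip

\noindent{\it Step three}: We show that all chambers are connected and have unit area. Let $M_s$ be the number of small cells. A chamber with no large cell contains at least two small ones, so $M-N\ge M_s/2$. By \eqref{eta}, the positive entries of $f$ add up to at most $0.233$, and the negative ones, in absolute value, to at most $c(\Om)+2\la U\le0.742$. Hence $\|f\|\le0.78$, and \eqref{master} becomes
\[
0.24\,M_s+0.377\,\|q\|^2\le0.39\,\|q\|\,.
\]
This forces $M_s=0$, so that $M=N$, and $\|q\|\le1.04$. All pressure differences are then less than $5/2$, and $U=0$ by Lemma \ref{lemma structure}(iii).

\medskip

\noindent{\it Step four}: We show that $\|f\|^2\le0.101$. Suppose that a cell $F$ has three obtuse corners. Then $\alpha\le1$, so $d(F)\le0.125$, and \eqref{Y} gives $Y(F)\le-0.22$. The improved form of \eqref{d count} would give $d(F)>0.129$. Hence $\sum_e(\bar a_e)_-<1/2$, and
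\[
S(F)\le2\la-0.22+0.125+\frac\la2<4.6\,.
\]
On the other hand, the sides of $\Om_Z$ have length at least $3/2$, so by \eqref{pick} those of $\Om$ have length at least $1.61$. Two of the three corners are not adjacent. The three corners therefore span a triangle of perimeter at least $1.61\,(2+\sqrt3)$, and $S(F)\ge1.61\,(2+\sqrt3)\,w>5.2$, a contradiction.

So each cell has at most two obtuse corners. Since now $f_h=d(\E(h))-c(\E(h))$,
\[
\|f\|^2\le\eta^2+2\,(6-2\alpha)\,c(\pi/3)^2\le0.101\,.
\]

\medskip

\noindent{\it Step five}: We prove that $q=0$. By \eqref{master} and step two, $0.56\,\|q\|\le\|f\|/2$. So $|\ka_e|\le\sqrt2\,\|q\|\le0.402$, and $|\de_e|\le0.503$ because $\ell_e\le5/2$. By \eqref{d perimeter}, $S(F)\le6.9$ for every cell. The left-hand side of \eqref{GB} is thus less than $\pi$ in absolute value, and $n+3m\le8$.

We can now improve \eqref{Ge} to
\begin{equation}\label{Ge2}
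G_e+\frac{\de_e^2}2\le C_e'\,\ka_e^2\,,\qquad C_e'=\begin{cases}0.056&\mbox{if $i_e=0$}\,,\\0.102&\mbox{if $i_e\ge1$}\,.\end{cases}
\end{equation}
Take again $\ka_e\ge0$. If $\bar a_e=0.27$, the left-hand side equals $\ka_e(y_e+\de_e\ell_e/4-0.27\la)\le0$. Otherwise $\la\bar a_e\ge0.147\,\ka_e\ell_e^3$, and \eqref{Ge2} follows by maximizing $\beta_e\ell+\ell^2/8-0.147\,\ell^3$.

Since $n+3m\le8$, we have $\sum_{e\subset\pa F}C'_e\le0.45$ for every cell. Inserting \eqref{Ge2} in \eqref{master}, we find
\[
\sum_e\de_e^2\le2\,\|f\|\,\|q\|-2.2\,\|q\|^2\le\frac{\|f\|^2}{2.2}<0.046\,.
\]
Suppose that the pressures are not all equal. Then some cell of maximal pressure has a neighbor of lower pressure. For this cell the two sides of \eqref{GB} are positive, and the right-hand side is a multiple of $\pi/3$. So the cell has at most five edges, and their angles $\de_e$ add up to at least $\pi/6$. This gives $\sum_e\de_e^2\ge\pi^2/180>0.054$, a contradiction. Hence $q=0$ and all edges are straight.

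\medskip

\noindent{\it Step six}: We identify $\E$. With $q=0$ and $M=N$, \eqref{identity}, \eqref{minkowski} and \eqref{comparison} give $L(\E)=L_*$ and $Q(u)=0$. After adding a common vector to all $\xi_F$, we may assume $u=0$. Dilate back to $\Om_Z$. There $\hat L=2|\Om_Z|$, so $p_F=1$ and $z_F=x-\xi_F$. On the $k$-th side we have $\xi_F\cdot\nu_k=H_k-\sqrt3/4$. Thus $\xi_F$ is a vertex of $Z$ whenever $F$ has a corner.

Every component of the interface reaches $\pa\Om_Z$ orthogonally, so the normals to the edges are unit vectors of $\LL$. By \eqref{jump}, $\xi_{F'}-\xi_F=\nu$ across each edge, and all $\xi_F$ belong to $\LL$. For a generic direction $\zeta$, a cell without corners has an edge with $\nu\cdot\zeta>0$: this is clear if it has no walls, and otherwise the edges at the two ends of a wall have opposite normals. So $\xi_F\cdot\zeta$ is maximal at a cell with a corner, and all $\xi_F$ belong to $Z$.

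The same jump relation shows that the field equal to $\xi_F$ on $F$ is the gradient of a convex function. The region where a convex function has a given gradient is convex, and adjacent cells have different gradients. So the $N$ points $\xi_F$ are distinct, and they exhaust $Z\cap\LL$. Therefore $\E$ is the equal-area power diagram with these sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm asymptotic}]
The lower bound is Theorem \ref{thm inequality}, after scaling. For the upper bound, rotate $\Om$ so that its sides are parallel to unit vectors of $\LL$. Let $\Om_N=R\,\Om$ have area $\frac{\sqrt3}2N$, and denote its support numbers and side lengths by $H_k$ and $l_k$. We must prove that
\begin{equation}\label{goal}
L_N(\Om_N)\le2|\Om_N|-\frac{\sqrt3}4P(\Om_N)+o(R)\,.
\end{equation}
Take a lattice polygon with the same normals as $\Om$, support numbers $H_k+O(1)$, and at least $N$ lattice points. Remove rows of lattice points along its first side for as long as at least $N$ points remain. After $O(1)$ steps we reach a lattice polygon $Z_N$ with $N+j$ lattice points, where $j$ is smaller than the number of those on its first side. Let $B$ be obtained from $Z_N\cap\LL$ by deleting the first $j$ points of that side.

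Let $H_k'$ be the support numbers of $\Om_{Z_N}$. By \eqref{pick},
\[
\sum_kl_k\,(H_k'-H_k)=|\Om_{Z_N}|-|\Om_N|+O(1)=\frac{\sqrt3}2\,j+O(1)\,.
\]
Let $\psi_N$ be the convex function defining the equal-area power diagram of $\Om_N$ with sites $B$. The functions $R^{-2}\psi_N(R\,\cdot)$ are equi-Lipschitz on $\overline\Om$. Their gradients push Lebesgue measure on $\Om$ forward to measures which converge to it. By the uniqueness part of Brenier's theorem \cite{brenier}, these functions converge uniformly, up to constants, to $|x|^2/2$. By convexity, their tangential derivatives converge locally uniformly in the interior of the first side.

Hence, on a part of the first side of $\Om_N$ of length $j-o(R)$, the tangential coordinate of $\xi(x)$ is smaller than that of every point of $B$ on the first side of $Z_N$. On that part $\xi(x)$ lies in a deeper row, so that $\xi\cdot\nu_1\le H_1'-\frac{\sqrt3}4-\frac{\sqrt3}2$. By \eqref{upper},
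\[
L_N(\Om_N)\le\sum_kl_k\Big(H_k'-\frac{\sqrt3}4\Big)-\frac{\sqrt3}2\,j+o(R)\,.
\]
Since $\sum_kl_kH_k=2|\Om_N|$, this is \eqref{goal}.
\end{proof}

\end{document}
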